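\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Imag}{Im}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}

\title{Isogeny Classes and the Zilber--Pink Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Pink's form of the Zilber--Pink conjecture for $Y(1)^n$ up to a factor in the dimension. On an arbitrary subvariety of dimension $k$, the points lying on special subvarieties of dimension $l$ are covered by finitely many special subvarieties of dimension at most $k+m(k)l$, where $m(k)$ depends only on $k$. We also show that a modular parameterization maps only boundedly many points of an isogeny class into a subgroup of given rank, with a bound independent of the class. Both results come from a new height bound for algebraically dependent isogenous $j$-invariants.
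\end{abstract}

\maketitle

\section{Introduction}

Algebraic relations between the $j$-invariants of isogenous elliptic curves should be rare unless a modular equation accounts for them. The Zilber--Pink conjecture \cite{Pink, Zilber} makes this precise. In Pink's form, it predicts for every subvariety $V\subseteq Y(1)^n$ of dimension $k$ that the points of $V$ lying on special subvarieties of dimension $l$ are covered by finitely many special subvarieties of dimension at most $k+l$. The case $l=0$ is the Andr\'e--Oort conjecture, proved by Pila \cite{Pila2011}. Here class field theory describes the Galois orbits, and K\"uhne \cite{Kuehne} used it to obtain effective results both on special points and on the independence of Heegner points. For $l\geq 1$ there is no such description, and the obstacle is that a point of small degree might have enormous height. In this article, we exclude such points as soon as sufficiently many coordinates are isogenous.

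We identify $Y(1)$ with the affine line and write $E_x$ for an elliptic curve with $j$-invariant $x$. The words \emph{isogenous}, \emph{CM} and \emph{non-CM} apply to numbers $x$ through the curves $E_x$. If $x$ and $y$ are isogenous, $N(x,y)$ denotes the least degree of an isogeny $E_x\rightarrow E_y$. The absolute logarithmic Weil height is denoted by $h$. Our starting point is the following inequality.

\begin{theorem}\label{theorem::height}
Let $f\in\IZ[X_0,\dots,X_k]$ $(k\geq 1)$ be non-zero and let $\gamma>0$. There is a constant $c_1=c_1(f,\gamma)$ with the following property. Let $z,x_0,\dots,x_k\in\IQbar$ be mutually isogenous and non-CM, and put $N_i=N(z,x_i)$. If $f(x_0,\dots,x_k)=0$, $N_k\geq c_1$, and
\begin{equation}\label{equation::scales}
N_{i+1}\geq N_k^{\gamma}N_i\qquad(0\leq i<k),
\end{equation}
then $h(z)\leq c_1N_k$.
\end{theorem}

Elimination theory would give a bound involving the product of $k$ isogeny degrees. In Theorem \ref{theorem::height} only the largest degree occurs, and it is measured from a center $z$ that we are free to choose. On the other hand, transcendence theory shows that numbers of small degree have height at least about the square root of their joint level. Among sufficiently many isogenous numbers, we either find $k+1$ that are close enough for elimination to succeed, or $k+1$ and a center for which Theorem \ref{theorem::height} beats this square root. This leads to our main result.

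\begin{theorem}\label{theorem::zilberpink}
For every $k\geq 1$ there is an integer $m(k)\leq \exp(O(k^7))$ such that the following holds. For each subvariety $V\subseteq Y(1)^n$ over $\IC$ of dimension at most $k$, there is a constant $B=B(V)$ such that, among any $m(k)+1$ mutually isogenous coordinates of a point of $V$, two are linked by an isogeny of degree at most $B$.
\end{theorem}

\begin{corollary}\label{corollary::pink}
Let $V\subseteq Y(1)^n$ be a subvariety of dimension $k\geq 1$ and let $l\geq 0$. The points of $V$ that lie on a special subvariety of dimension at most $l$ are contained in finitely many special subvarieties of dimension at most
\begin{equation*}
k+m(k)\,l .
\end{equation*}
In particular, they are not Zariski dense in $V$ if $V$ is irreducible, $V$ lies in no proper special subvariety, and $n>k+m(k)l$.
\end{corollary}

For curves, the Zilber--Pink conjecture was proved by Habegger and Pila \cite{HP2012} under an asymmetry condition on the degrees, and by Daw and Orr \cite{DawOrr} under a condition at the boundary. Papas \cite{Papas} recently settled all curves in $Y(1)^3$, which gives the optimal value $m(1)=2$ in Theorem \ref{theorem::zilberpink}. In higher dimension, the results known to us concern special points \cite{Pila2011}, finitely many fixed isogeny classes \cite{HP2012}, atypical components without constant coordinates \cite{PT2016}, or varieties that are far from being defined over $\IQbar$ \cite{AEF}. Corollary \ref{corollary::pink} imposes no condition on the dimension, the degrees, the boundary, or the field of definition of $V$. It appears to be new already for surfaces and special curves.

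It does not give the full conjecture, which predicts $m(k)=k+1$ in Theorem \ref{theorem::zilberpink} and the factor $1$ in Corollary \ref{corollary::pink}. For example, it says nothing about two disjoint isogeny relations on a curve in $Y(1)^4$. We also make no claim that $B$ is effective.

The method applies equally to linear relations on an elliptic curve, although their coefficients are unbounded. The main example for the next theorem is a modular parameterization $\pi:X_0(M)\rightarrow E$, with $\varphi$ the $j$-invariant.

\begin{theorem}\label{theorem::independence}
Let $X$ be a smooth irreducible projective curve and $E$ an elliptic curve, both over $\IQbar$. Let $\varphi:X\rightarrow\IP^1$ and $\pi:X\rightarrow E$ be non-constant morphisms over $\IQbar$. For each $r\geq 0$, there is a constant $c_2=c_2(\varphi,\pi,r)$ such that
\begin{equation*}
\#\{P\in X(\IC)\mid \varphi(P)\in\Sigma,\ \pi(P)\in\Gamma\}\leq c_2
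\end{equation*}
for every isogeny class $\Sigma\subset\IC$ and every subgroup $\Gamma\subset E(\IC)$ of rank at most $r$.
\end{theorem}

Independence of the images of CM-points was established by Rosen and Silverman \cite{RS}, Buium and Poonen \cite{BP}, K\"uhne \cite{Kuehne}, and Pila and Tsimerman \cite{PT2022}. For a \emph{fixed} non-CM class $\Sigma$, Baldi \cite{Baldi} proved finiteness, and \cite{PT2022} gives a bound depending on $r$ and $\Sigma$. These proofs use that Galois orbits in a fixed class are large. The point of Theorem \ref{theorem::independence} is that $c_2$ does not depend on $\Sigma$.

Several ideas are borrowed. Playing an upper bound obtained at the cusps against an isogeny estimate is the strategy of Bilu and Parent \cite{BiluParent}. Points of large degree are treated by the Pila--Zannier method in the form given to it in \cite{HP2016, PT2022}. The new ingredients are Theorem \ref{theorem::height} and the choice of the center in Section \ref{subsection::center}.

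\section{Preliminaries}

Constants implicit in $\ll$ and $O(\cdot)$ depend only on the data fixed in the statement being proved. They never depend on the points or on their isogeny class.

\subsection{Special subvarieties}\label{subsection::special}
Subvarieties are Zariski closed but possibly reducible. Let $\Phi_N$ be the $N$-th modular polynomial. Up to sign, it is monic of degree at most $N^2$ in each variable. A \emph{weakly special} subvariety of $Y(1)^n$ of dimension $l$ is a product $S=\{a\}\times S_1\times\cdots\times S_l$ with respect to a partition $I_0,I_1,\dots,I_l$ of the coordinates, where $I_0$ may be empty and each $S_s\subseteq Y(1)^{I_s}$ is an irreducible curve on which any two coordinates satisfy an equation $\Phi_N=0$. It is \emph{special} if the coordinates of $a$ are CM. We say that $S$ has \emph{complexity at most $B$} if all these $N$ are at most $B$, and that $S$ is a \emph{fiber} if $I_1,\dots,I_l$ are singletons. By the Andr\'e--Oort theorem \cite{Pila2011}, every subvariety of $Y(1)^n$ contains only finitely many maximal special subvarieties.

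A tuple $x=(x_1,\dots,x_n)$ is called \emph{$B$-separated} if no two of its coordinates are linked by an isogeny of degree at most $B$. A weakly special subvariety of complexity at most $B$ that contains a $B$-separated point is a fiber. We write $x_I=(x_i)_{i\in I}$. For a finite set or tuple $A$ of mutually isogenous numbers, we put $N(A)=\max_{x,y\in A}N(x,y)$.

\subsection{Isogeny classes}\label{subsection::trees}
Let $\Sigma$ be the isogeny class of a non-CM curve $\IC/\Lambda$. Its elements correspond to the lattices in $\Lambda\otimes\IQ$ up to scaling by $\IQ^\times$. Hence $\Sigma$ is the restricted product, over all primes $p$, of the vertex sets of the Bruhat--Tits trees $\mathcal{T}_p$ of $\mathrm{PGL}_2(\IQ_p)$. We give the edges of $\mathcal{T}_p$ length $\log p$ and write $\rho_p(x,y)$ for the distance between the $p$-components of $x,y\in\Sigma$. Then
\begin{equation*}
\rho(x,y):=\sum_p\rho_p(x,y)=\log N(x,y).
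\end{equation*}

Let $A\subset\Sigma$ be finite and non-empty, with image $A_p$ in $\mathcal{T}_p$. Let $D_p(A)$ be the diameter of $A_p$, and choose a segment $\sigma_p(A)$ of this length with endpoints in $A_p$. Let $R_p(A)$ be the largest distance from a point of $A_p$ to $\sigma_p(A)$. Finally, let $L_p(A)$ be the largest total length of a subtree spanned by at most three points of $A_p$, and set $L(A)=\sum_pL_p(A)$. We think of $e^{L(A)}$ as the joint level of $A$. The quantity $L(A)$ is monotone in $A$, and
\begin{equation}\label{equation::level}
\log N(A)\leq\sum_p\bigl(D_p(A)+R_p(A)\bigr)\leq L(A).
\end{equation}

For $x,y\in\Sigma$, there is exactly one cyclic subgroup $C\subset E_x$ with $j(E_x/C)=y$. If $x$, $y$ and $E_x$ are defined over a number field $K$, then $C$ and all its subgroups are therefore stable under $\Gal(\IQbar/K)$.

\subsection{Heights}\label{subsection::heights}
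Let $\mathcal{F}$ be the closed standard fundamental domain in the upper half plane $\mathcal{H}$. For a place $v$ of $\IQbar$, we normalize $|\cdot|_v$ to extend a standard absolute value of $\IQ$ and write $\IC_v$ for the completion. If $v$ is finite, put $\lambda_v(x)=\log\max\{1,|x|_v\}$. If $v$ is archimedean, put $\lambda_v(x)=2\pi\Imag\tau$, where $\tau\in\mathcal{F}$ and $j(\tau)=x$ in $\IC_v\approx\IC$. In this case, $\lambda_v(x)=\log\max\{1,|x|_v\}+O(1)$. For $x$ in a number field $K$, we thus have
\begin{equation*}
\tilde h(x):=\sum_v w_v\lambda_v(x)=h(x)+O(1),\qquad w_v=[K_v:\IQ_v]/[K:\IQ],
\end{equation*}
where $v$ runs through the places of $K$. By \cite[Theorem 1.1]{Pazuki}, isogenous $x,y\in\IQbar$ satisfy
\begin{equation}\label{equation::pazuki}
|h(x)-h(y)|\leq 10+12\log N(x,y).
\end{equation}
The stable Faltings height satisfies $h_F(E_x)\leq h(x)/12+O(1)$ by \cite[Proposition 2.1]{Silverman}.

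We need the period theorem of Gaudron and R\'emond \cite[Th\'eor\`eme 1.3]{GR}. Let $(\mathcal{A},\mathcal{L})$ be a polarized abelian variety over a number field $K\subset\IC$ of degree $d$, and let $\omega\neq 0$ be a period. If $\mathcal{A}_\omega$ is the smallest abelian subvariety whose tangent space contains $\omega$, then
\begin{equation}\label{equation::period}
(\deg_{\mathcal{L}}\mathcal{A}_\omega)^{1/\dim\mathcal{A}_\omega}\ll d\,\|\omega\|_{\mathcal{L}}^2\max\{1,h_F(\mathcal{A}),\log(d\|\omega\|_{\mathcal{L}}^2)\}.
\end{equation}
Here $\|\cdot\|_{\mathcal{L}}$ is given by the Riemann form, and the constant depends only on $\dim\mathcal{A}$.

Two further results are used only in Section \ref{section::independence}. Fix an elliptic curve $E/\IQbar$, with N\'eron--Tate height $\hat h$, and an integer $n\geq 2$. Let $\mathcal{C}\subset E^n$ be an irreducible curve over $\IQbar$ that lies in no translate of a proper algebraic subgroup. By \cite[Theorem 1.2]{VV}, a point $Q\in\mathcal{C}$ with linearly dependent coordinates satisfies
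\begin{equation}\label{equation::viada}
\hat h(Q)\ll(1+h(\mathcal{C}))(\deg\mathcal{C})^n .
\end{equation}
Degree and height refer to a fixed Weierstrass--Segre embedding. By Zhang's inequality \cite[Theorem 5.2]{Zhang}, we have $h(\mathcal{C})\ll(1+\mu)\deg\mathcal{C}$ if $\mathcal{C}$ contains infinitely many points of height at most $\mu$. Secondly, let $Q_1,\dots,Q_n\in E$ be defined over a field of degree at most $d$, with $\hat h(Q_i)\leq h_0$ and $h_0\geq 1$. By Masser's estimates (\cite[Theorem E]{Masser1988}, \cite{Masser1989}), the lattice of their $\IZ$-linear relations is generated by vectors $a$ with
\begin{equation}\label{equation::masser}
\max_i|a_i|\leq(2dh_0)^{O(1)}.
\end{equation}

\subsection{Point counting and functional transcendence}\label{subsection::counting}
Definability refers to the o-minimal structure $\IR_{\mathrm{an},\exp}$, in which $j|_{\mathcal{F}}$ is definable. If $\tau,\tau'\in\mathcal{F}$ and $\Phi_N(j(\tau),j(\tau'))=0$, then $\tau'=g\tau$ for an integer matrix $g$ of positive determinant with entries $\ll N^{10}$ (\cite[Lemma 5.2]{HP2012}).

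We use the counting theorem in the form of \cite[Corollary 7.2]{HP2016}. Let $Z\subseteq\IR^a\times\IR^b$ be definable and let $\kappa>0$. There is a constant $c(Z,\kappa)$ with the following property. Let $\Xi\subset\IR^b$ be a set of more than $c(Z,\kappa)H^\kappa$ points, each of which lifts to a point of $Z$ whose first component is rational of height at most $H$. Then there is a continuous path $(\alpha,\beta):[0,1]\rightarrow Z$, real analytic on $(0,1)$, such that $\alpha$ is semi-algebraic, $\beta$ is non-constant, and $\beta(0)\in\Xi$. Note that the coordinates of $\alpha$ generate a field of transcendence degree at most $1$ over $\IC$.

Next, let $E$ be an elliptic curve, let $n'\in\{0,n\}$, and let $u:\mathcal{H}^n\times\IC^{n'}\rightarrow Y(1)^n\times E^{n'}$ be the uniformization. For each subvariety $V\subseteq Y(1)^n\times E^{n'}$, there is a constant $B$ with the following property. Let $\beta:(0,1)\rightarrow u^{-1}(V)$ be a non-constant real analytic path whose complex coordinates generate a field of transcendence degree $w$ over $\IC$. Then there are an irreducible subvariety $U\subseteq V$ containing the image of $u\circ\beta$, a weakly special $S\subseteq Y(1)^n$ of complexity at most $B$, and a translate $T\subseteq E^{n'}$ of an abelian subvariety such that
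\begin{equation}\label{equation::axschanuel}
U\subseteq S\times T,\qquad \dim S+\dim T-\dim U\leq w-1.
\end{equation}
This is the uniform version of the Ax--Schanuel theorem \cite{Gao, PT2016}. Indeed, $\beta$ lies in a positive-dimensional component of the intersection of $u^{-1}(V)$ with an algebraic variety of dimension $w$. This component lies in a Zariski optimal one of defect at most $w-1$. Zariski optimal components are cut out by weakly special subvarieties, and only finitely many modular equations occur in these. We refer to \cite[Sections 5 and 6]{HP2016} for $n'=0$ and to \cite[Section 3]{PT2022} for $n'=n$.

\section{Heights in isogeny classes}

\subsection{Upper bounds}\label{subsection::upper}
In this section, we prove Theorem \ref{theorem::height}. We begin by following the distance to the cusp along an isogeny.

\begin{lemma}\label{lemma::tate}
Let $z\in\IQbar$ and let $C\subset E_z$ be cyclic of order $N$. For $g\mid N$, put $z_g=j(E_z/C[g])$. For each place $v$ of $\IQbar$ with $\lambda_v(z)>0$, there is a divisor $g$ of $N$ such that
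\begin{enumerate}
\item $\lambda_v(z_g)\geq g\lambda_v(z)$, and
\item $\lambda_v(z_N)=g^2\lambda_v(z)/N$, provided that $v$ is finite or $\lambda_v(z)\geq 2\pi N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<|q|_v<1$ and let $y$ be the $j$-invariant of $\IC_v^\times/q^{\IZ}$. Then $\lambda_v(y)\geq-\log|q|_v$, with equality if $v$ is finite or $-\log|q|_v\geq 2\pi$.

Write $E_z(\IC_v)=\IC_v^\times/q^\IZ$ with $-\log|q|_v=\lambda_v(z)$, and let $\tilde C\subset\IC_v^\times$ be the preimage of $C$. The elements of absolute value $1$ in $\tilde C$ inject into $C$. They hence form a group $\mu_g$ of roots of unity, which maps onto $C[g]$. The $g$-th power map identifies $E_z/C[g]$ with $\IC_v^\times/q^{g\IZ}$. It identifies $E_z/C$ with $\IC_v^\times/q_1^{\IZ}$, where $q_1^\IZ$ contains $q^{g\IZ}$ with index $N/g$. Thus we may take $-\log|q_1|_v=g^2\lambda_v(z)/N$, and both assertions follow.
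\end{proof}

A large value of $g$ costs height by the first assertion. Since $z_g$ has about the same height as $z$, the integer $g$ must be small at most places.

\begin{lemma}\label{lemma::place}
Given $k\geq 1$ and $\gamma>0$, there is a constant $c_3$ with the following property. Let $z,x_0,\dots,x_k\in\IQbar$ be mutually isogenous and non-CM. Suppose that the degrees $N_i=N(z,x_i)$ satisfy \eqref{equation::scales} and $N_k\geq c_3$. Let $\Omega$ be a finite set of places of $\IQ$ containing $\infty$, and let $\Theta\geq 2\pi$. If $h(z)\geq c_3\cdot\#\Omega\cdot\Theta N_k$, then there is a place $v$ of $\IQbar$ such that
\begin{equation}\label{equation::hierarchy}
\lambda_v(x_i)\geq N_k^{\gamma/2}\lambda_v(x_{i+1})>0\qquad(0\leq i<k),
\end{equation}
and such that $\lambda_v(x_k)\geq\Theta$ if $v$ lies over $\Omega$.
\end{lemma}

\begin{proof}
Let $z_{i,g}$, for $g\mid N_i$, be the intermediate $j$-invariants of the cyclic isogeny from $z$ to $x_i$. Choose a number field $K$ containing all of them, and extend each of its places to $\IQbar$. If $c_3$ is large, \eqref{equation::pazuki} gives $\tilde h(z_{i,g})\leq 2\tilde h(z)$.

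For each place $v$ of $K$ with $\lambda_v(z)>0$, Lemma \ref{lemma::tate} provides divisors $g_i(v)$ of $N_i$. For fixed $i$ and $g$, its first assertion yields
\begin{equation*}
\sum_{g_i(v)=g}w_v\lambda_v(z)\leq\frac{\tilde h(z_{i,g})}{g}\leq\frac{2\tilde h(z)}{g}.
\end{equation*}
Each $N_i$ has $\ll N_k^{\gamma/8}$ divisors. Summing over all $i$ and all $g>N_k^{\gamma/4}$, we obtain at most $\tilde h(z)/2$ if $c_3$ is large. Hence the places with $g_i(v)\leq N_k^{\gamma/4}$ for all $i$ contribute at least $\tilde h(z)/2$ to $\tilde h(z)$.

The places over $\Omega$ with $\lambda_v(z)<\Theta N_k$ contribute at most $\#\Omega\cdot\Theta N_k<\tilde h(z)/2$. Consequently, there is a place $v$ with $\lambda_v(z)>0$ and $g_i(v)\leq N_k^{\gamma/4}$ for all $i$, which satisfies $\lambda_v(z)\geq\Theta N_k$ if it lies over $\Omega$. The second assertion of Lemma \ref{lemma::tate} gives
\begin{equation*}
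\lambda_v(z)/N_i\leq\lambda_v(x_i)\leq N_k^{\gamma/2}\lambda_v(z)/N_i ,
\end{equation*}
and we conclude by \eqref{equation::scales}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem::height}]
Order the monomials lexicographically with $X_0>\dots>X_k$, and let $a_eX^e$ be the leading term of $f$. Let $\Omega$ consist of $\infty$ and the primes dividing $a_e$, and choose $\Theta$ large in terms of $f$. Suppose that $h(z)>c_1N_k$ with $c_1$ large, and take $v$ as in Lemma \ref{lemma::place}. If $X^{e'}$ is another monomial of $f$, and $i$ is the first index with $e_i\neq e_i'$, then \eqref{equation::hierarchy} gives
\begin{equation*}
\sum_{s}(e_s-e'_s)\lambda_v(x_s)\geq\bigl(1-k\deg(f)N_k^{-\gamma/2}\bigr)\lambda_v(x_i)\geq\lambda_v(x_k)/2 .
\end{equation*}
If $v$ does not lie over $\Omega$, then $a_ex^e$ is strictly larger at $v$ than every other term of $f(x)$. If $v$ lies over $\Omega$, then $\lambda_v(x_k)\geq\Theta$, so $|a_ex^e|_v$ exceeds the sum of the absolute values of the other terms. Both cases contradict $f(x)=0$.
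\end{proof}

\subsection{Lower bounds}\label{subsection::lower}
Throughout this section, $A$ is a finite non-empty subset of a non-CM isogeny class $\Sigma\subset\IQbar$. We put $K=\IQ(A)$ and $d=[K:\IQ]$. The first lemma is an isogeny estimate for the joint level. For two curves it is due to Gaudron and R\'emond \cite{GR}, following the construction of Masser and W\"ustholz \cite{MW}; Le Fourn \cite{LeFourn} gave a related estimate for Borel and Cartan level structures.

\begin{lemma}\label{lemma::isogeny}
With a constant depending only on $\#A$, we have
\begin{equation*}
e^{L(A)/2}\ll d\,\bigl(1+\log d+\max_{x\in A}h(x)\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Write $A=\{x_1,\dots,x_n\}$. Choose curves $E_i/K$ with $j$-invariants $x_i$ and commensurable lattices $\Lambda_i\subset\IC$ with $E_i(\IC)\approx\IC/\Lambda_i$. Consider the order
\begin{equation*}
\mathcal{O}=\{\phi\in\End_\IR(\IC)\mid\phi(\Lambda_i)\subseteq\Lambda_i\text{ for all }i\}.
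\end{equation*}
We claim that $[\End_\IZ(\Lambda_1):\mathcal{O}]\geq e^{L(A)}$. Fix $p$, and take three points of $A_p$, not necessarily distinct, spanning a subtree of length $L_p(A)$. In suitable coordinates, they are the classes of the lattices $\IZ_pu_s+p^{r_s}\IZ_p^2$, where $u_1=(1,0)$, $u_2=(0,1)$, $u_3=(1,1)$ and $(r_1+r_2+r_3)\log p=L_p(A)$. An element $\phi$ of $\mathcal{O}\otimes\IZ_p$ preserves these lattices, and hence the sum $\IZ_p^2$ of the first two. Its matrix is therefore integral, and
\begin{equation*}
p^{r_1}\mid\phi_{21},\qquad p^{r_2}\mid\phi_{12},\qquad p^{r_3}\mid\phi_{11}+\phi_{12}-\phi_{21}-\phi_{22}.
\end{equation*}
These conditions define a subgroup of index $e^{L_p(A)}$. All maximal orders of the matrix algebra over $\IQ_p$ have the same volume, so the claim follows.

Choose bases $\omega_{i1},\omega_{i2}$ of $\Lambda_i$ with $\tau_i=\omega_{i2}/\omega_{i1}\in\mathcal{F}$. Then $\omega=(\omega_{is})_{i,s}$ is a period of $\mathcal{A}=\prod_iE_i^2$. The map $\End_\IR(\IC)\rightarrow\IC^{2n}$, $\phi\mapsto(\phi(\omega_{is}))$, is injective and $\IC$-linear, and the preimage of the period lattice is $\mathcal{O}$. Its image is therefore the tangent space of an abelian surface, and it contains $\omega$. This surface is $\mathcal{A}_\omega$, because otherwise $\mathcal{O}\cap\IC$ would have rank $2$ and $E_1$ would have CM. The projection $\mathcal{A}_\omega\rightarrow E_1^2$ is an isogeny of degree $[\End_\IZ(\Lambda_1):\mathcal{O}]$.

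For the principal polarization of $E_i$, we have $\|\omega_{i1}\|^2=1/\Imag\tau_i$ and $\|\omega_{i2}\|^2=|\tau_i|^2/\Imag\tau_i$. The product of these numbers is at most $4/3$. Let $t=\max_{i,s}\|\omega_{is}\|^2$, and give the factor $(i,s)$ of $\mathcal{A}$ the multiple $a_{is}=\lceil t/\|\omega_{is}\|^2\rceil$ of its principal polarization. The product polarization $\mathcal{L}$ satisfies $\|\omega\|_{\mathcal{L}}^2\leq 4nt$. Discarding the nef contributions of the factors with $i\neq 1$, we find
\begin{equation*}
\deg_{\mathcal{L}}\mathcal{A}_\omega\geq 2a_{11}a_{12}[\End_\IZ(\Lambda_1):\mathcal{O}]\geq t^2e^{L(A)}.
\end{equation*}
Insert this in \eqref{equation::period} and cancel $t$. Since $t\ll d(1+\max_ih(x_i))$ and $h_F(\mathcal{A})\ll 1+\max_ih(x_i)$, the lemma follows.
\end{proof}

The second lemma says that each $A_p$ stays close to a segment if $d$ is small. It rests on Serre's description of inertia \cite[Section 1]{Serre}.

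\begin{lemma}\label{lemma::thin}
For every prime $p$, we have $e^{R_p(A)}\ll d$ with an absolute constant.
\end{lemma}

\begin{proof}
Write $R_p(A)=r\log p$ and assume $r\geq 1$. Let $x_1,x_2\in A$ give the endpoints of $\sigma_p(A)$, and let $x_3\in A$ give a point at distance $R_p(A)$ from it. Since $\sigma_p(A)$ is a diameter, all three points have distance at least $R_p(A)$ from the branch point of the tree they span. Define $y\in\Sigma$ by replacing the $p$-component of $x_1$ with this branch point. It is an intermediate $j$-invariant of the cyclic isogeny from $x_1$ to $x_2$, so $y\in K$. The cyclic isogenies from $y$ to $x_1,x_2,x_3$ provide three Galois stable cyclic subgroups of order $p^r$ in $E_y/K$ with pairwise trivial intersections. Hence $\Gal(\IQbar/K)$ acts on $E_y[p^r]$ by scalars.

Complete $K$ at a place over $p$, and pass to an extension $K'$ of bounded degree over which $E_y$ has good or split multiplicative reduction. The ramification index $e'$ of $K'/\IQ_p$ is $\ll d$.

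If the reduction is ordinary or multiplicative, inertia acts trivially on a cyclic quotient of $E_y[p^r]$ of order $p^r$. It then acts trivially on $E_y[p^r]$, and hence on $\mu_{p^r}$. This gives $e'\geq p^{r-1}(p-1)$.

If the reduction is supersingular, the $p^{2r-2}(p^2-1)$ points of exact order $p^r$ lie in the formal group. They are the zeros of the power series $[p^r]/[p^{r-1}]$, whose constant term is $p$, so their valuations add up to that of $p$. They are defined over an extension of $K'$ of degree at most $p^{r-1}(p-1)$. Thus $p^{2r-2}(p^2-1)\leq e'p^{r-1}(p-1)$, which gives $e'\geq p^r$.
\end{proof}

\subsection{The choice of a center}\label{subsection::center}
The next lemma concerns only the geometry of a product of trees. What matters is that the factor $1/2-\gamma$ in its second alternative is smaller than the exponent $1/2$ in Lemma \ref{lemma::isogeny}.

\begin{lemma}\label{lemma::center}
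Let $k\geq 1$ and $0<\varepsilon\leq 1$, and put
\begin{equation*}
\delta=\frac{1}{32k},\quad \nu=\binom{k+1}{2},\quad\gamma=\frac{\delta\varepsilon}{8\nu^2},\quad\eta=\frac{\gamma}{k+1},\quad m_0=\lceil k2^{5k}e^{3/\eta}\rceil .
\end{equation*}
Let $A$ be a finite subset of a non-CM isogeny class $\Sigma$ with $\#A\geq m_0$. Write $L=L(A)$ and assume $R_p(A)\leq\eta L/3$ for all $p$. Then there are distinct $x_0,\dots,x_k\in A$ such that
\begin{enumerate}
\item $\rho(x_0,x_i)\leq\varepsilon L$ for all $i$, or
\item some $z\in\Sigma$ satisfies $\rho(z,x_k)\leq(1/2-\gamma)L$ and $\rho(z,x_{i+1})\geq\rho(z,x_i)+\gamma L$ for $0\leq i<k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale all lengths so that $L=1$, and suppose that (1) holds for no choice of points. Every closed ball of radius $\varepsilon$ around a point of $A$ then contains at most $k$ points of $A$. Hence $A$ has a subset $A'$ with at least $\#A/k$ elements whose mutual distances exceed $\varepsilon$.

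We first pass to a subset that is small in every single tree. Cut $\sigma_p(A)$ into at most $1+3D_p(A)/\eta\leq e^{3D_p(A)/\eta}$ intervals of length at most $\eta/3$. Sort the points of $A'$ according to the intervals that contain their projections to the segments $\sigma_p(A)$. By \eqref{equation::level}, there are at most $e^{3/\eta}$ possibilities. We obtain a subset $A''\subseteq A'$ with $\#A''\geq 2^{5k}$ and
\begin{equation}\label{equation::atoms}
D_p(A'')\leq\eta/3+2R_p(A)\leq\eta\qquad\text{for all }p.
\end{equation}
Let $M_p$ be the vertex set of the subtree spanned by $A''_p$, and put $M=\prod_pM_p\subset\Sigma$.

Next, we find a subset $J\subset A''$ with $k+1$ elements and a probability measure on $M$ whose expectations satisfy
\begin{equation}\label{equation::mean}
\mathbb{E}\,\rho(z,x)\leq 1/2-\delta\qquad\text{for all }x\in J.
\end{equation}
Put $D=\sum_pD_p(A'')$ and $R=\sum_pR_p(A'')$, so that $D+R\leq 1$.

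Suppose that $R\geq 2\delta$. The midpoint of $\sigma_p(A'')$ has distance at most $D_p(A'')/2$ from every point of $A''_p$. Let the $p$-component of $z$ be this midpoint if it is a vertex, and otherwise one of the two adjacent vertices, each with probability $1/2$. Then $\mathbb{E}\,\rho(z,x)\leq D/2\leq 1/2-\delta$ for all $x\in A''$, and any $J$ will do.

Suppose that $R<2\delta$. Here we use the averaging argument behind Plotkin's bound for codes. The mutual distances of $s$ points on a segment of length $\ell$ add up to at most $s^2\ell/4$. Projecting to the segments $\sigma_p(A'')$, we see that among any $s=4k+1$ points of $A''$, two have distance at most
\begin{equation*}
\frac{s}{2(s-1)}D+2R\leq\frac12+\frac{1}{8k}+4\delta=\frac12+\frac1{4k}.
\end{equation*}
Since $\#A''\geq\binom{5k}{k}$, Ramsey's theorem provides a set $J$ of $k+1$ points all of whose mutual distances obey this bound. For the uniform measure on $J$ and each $x\in J$, we get
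\begin{equation*}
\mathbb{E}\,\rho(z,x)\leq\frac{k}{k+1}\Bigl(\frac12+\frac1{4k}\Bigr)=\frac12-\frac1{4(k+1)}.
\end{equation*}
This proves \eqref{equation::mean} in both cases.

We now separate the distances. Define $\theta:M\rightarrow\IR^J$ by $\theta(z)=(\rho(z,x))_{x\in J}$. By \eqref{equation::mean}, the convex hull of $\theta(M)$ contains a vector $y^0$ with entries at most $1/2-\delta$. For each of the $\nu$ pairs $\{a,b\}\subseteq J$, choose a parameter $t_{ab}\in[0,1]$. The convex hull also contains
\begin{equation*}
y=(1-\delta)y^0+\frac{\delta}{\nu}\sum_{\{a,b\}}\bigl(t_{ab}\theta(a)+(1-t_{ab})\theta(b)\bigr).
\end{equation*}
The entries of $y$ are at most $(1-\delta)(1/2-\delta)+\delta\leq 1/2-\delta/4$. The difference $y_a-y_b$ is an affine function of $t_{ab}$ whose slope has absolute value $2\delta\rho(a,b)/\nu\geq 2\delta\varepsilon/\nu$. The parameters with $|y_a-y_b|<3\gamma$ for some pair therefore form a set of measure at most $3\gamma\nu^2/(\delta\varepsilon)<1$. We may thus assume that any two entries of $y$ differ by at least $3\gamma$.

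It remains to approximate $y$ by a point of $\theta(M)$. This set is the Minkowski sum of the sets $\theta_p(M_p)$, where $\theta_p$ is defined by means of $\rho_p$. By the Shapley--Folkman lemma \cite[Appendix 2]{Starr}, we can write $y=\sum_py^{(p)}$, where each $y^{(p)}$ lies in the convex hull of $\theta_p(M_p)$ and all but at most $\dim\IR^J=k+1$ of them lie in $\theta_p(M_p)$ itself. Replace each exceptional $y^{(p)}$ by any element of $\theta_p(M_p)$. By \eqref{equation::atoms}, we obtain a point $z\in M$ such that $\theta(z)$ differs from $y$ by at most $(k+1)\eta=\gamma$ in each entry. As $2\gamma\leq\delta/4$, alternative (2) holds once $J$ is ordered by the distance from $z$.
\end{proof}

The two applications use the results of Sections \ref{subsection::lower} and \ref{subsection::center} only through the following statement.

\begin{lemma}\label{lemma::dichotomy}
Let $k\geq 1$ and $0<\varepsilon\leq 1$, and let $\gamma$ and $m_0$ be the constants of Lemma \ref{lemma::center} for $k$ and $\varepsilon/3$. For each $n\geq m_0$, there are $\kappa>0$ and $c_4$ with the following property. Let $A$ be a subset of a non-CM isogeny class $\Sigma\subset\IQbar$ such that
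\begin{equation*}
m_0\leq\#A\leq n,\qquad N(A)\geq c_4,\qquad[\IQ(x):\IQ]\leq N(A)^\kappa\ \text{ for all }x\in A.
\end{equation*}
Then there are distinct $x_0,\dots,x_k\in A$ such that
\begin{enumerate}
\item $N(x_0,x_i)\leq h(x_0)^\varepsilon$ for all $i$, or
\item for some $z\in\Sigma$, the degrees $N_i=N(z,x_i)$ satisfy \eqref{equation::scales} and $N_k\leq h(z)^{1-\gamma}$, and moreover $[\IQ(A):\IQ]\leq h(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\kappa=\eta/(4n)$ with $\eta$ as in Lemma \ref{lemma::center}. By \eqref{equation::level}, $L=L(A)$ is large and $[\IQ(A):\IQ]\leq e^{\eta L/4}$. Lemma \ref{lemma::thin} gives $R_p(A)\leq\eta L/3$ for all $p$, so Lemma \ref{lemma::center} applies. By Lemma \ref{lemma::isogeny} and \eqref{equation::pazuki}, every $z\in\Sigma$ within distance $L$ of $A$ satisfies
\begin{equation*}
h(z)\geq e^{(1-\gamma)L/2}\geq e^{L/3}.
\end{equation*}
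Since $1-2\gamma\leq(1-\gamma)^2$, the two alternatives of Lemma \ref{lemma::center} imply those stated here.
\end{proof}

\section{Proof of Theorem \ref{theorem::zilberpink}}\label{section::zilberpink}

We first use point counting to bound degrees.

\begin{lemma}\label{lemma::degree}
Let $V\subset Y(1)^n$ be a subvariety of codimension at least $2$, defined over a finitely generated field $K_0\subset\IC$, and let $\kappa>0$. If $B$ is large enough, then for each $B$-separated point $x\in V$ with mutually isogenous non-CM coordinates, there is a set $I$ of at least two indices such that $[K_0(x_I):K_0]\leq N(x_I)^\kappa$.
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=2$, the variety $V$ is finite and there is nothing to prove. The lines in $V$ parallel to the $i$-th axis are parameterized by a subvariety of $Y(1)^{n-1}$ of codimension at least $2$, defined over $K_0$. If $x$ lies on such a line, we apply the induction hypothesis. We may hence assume that no conjugate of $x$ under $\Aut(\IC/K_0)$ lies on a line in $V$ parallel to an axis.

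Suppose that $x$ has more than $N(x)^\kappa$ conjugates. Each of them gives a point of the definable set
\begin{equation*}
\{(g,\tau)\in\GL_2^+(\IR)^n\times\mathcal{F}^n\mid u(\tau)\in V,\ \tau_i=g_i\tau_1\text{ for all }i\}
\end{equation*}
with $g$ integral of height $\ll N(x)^{10}$. As $N(x)>B$ is large, the counting theorem yields a path $(g(t),\tau(t))$ in this set such that $g$ is semi-algebraic, $\tau$ is non-constant, and $u(\tau(0))$ is a conjugate $x'$ of $x$. Apply \eqref{equation::axschanuel} to $\tau$. The variety $S$ contains the $B$-separated point $x'$, so it is a fiber.

If some $\tau_i$ is constant, then all coordinates of $\tau$ lie in $\IC(g)$, and $w=1$. Thus $U=S$, and $V$ contains a line through $x'$ parallel to an axis. If no $\tau_i$ is constant, then $S=Y(1)^n$ and $w\leq 2$, so $\dim V\geq\dim U\geq n-1$. Both conclusions are false. We may therefore take $I=\{1,\dots,n\}$.
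\end{proof}

We turn to the theorem. Take $\varepsilon=1/(4k+2)$ in Lemma \ref{lemma::dichotomy} and set $m(k)=m_0+k$. Then $\log m(k)\ll k^7$. Suppose that the theorem fails for $V$. After projecting to suitable coordinates, we may assume that $n=m_0+k+1$ and that $V$ contains $B$-separated points $x$ with mutually isogenous coordinates for arbitrarily large $B$. We may further assume that these points are all CM, all transcendental, or all algebraic and non-CM.

In the CM case, they lie on finitely many special subvarieties of $V$. For large $B$, a subvariety from this list that contains $x$ is a fiber, and it has at least $n-k\geq 2$ constant coordinates. Two coordinates of $x$ thus belong to a fixed finite set, which bounds $B$.

In the transcendental case, we use an argument of Pila \cite{Pila2017}. Let $K_0$ be a finitely generated field of definition of $V$. Lemma \ref{lemma::degree} provides $i\neq j$ such that $d=[K_0(x_i,x_j):K_0]\leq N^{1/2}$, where $N=N(x_i,x_j)>B$. The field $\IQbar K_0(x_i,x_j)$ has degree $\ll d$ over a purely transcendental extension of $\IQbar$, and it contains the function field of $X_0(N)$. Restricting to a general line, we find a curve of gonality $\ll d$ that dominates $X_0(N)$. Hence $X_0(N)$ has gonality $\ll N^{1/2}$. Its gonality is $\gg N$ by \cite{Abramovich}, which again bounds $B$.

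There remains the algebraic non-CM case. Replacing $V$ by the Zariski closure of our points together with its Galois conjugates, we may assume that $V$ is defined over $\IQ$. It still has dimension at most $k$. For each ordered choice of $k+1$ coordinates, fix a non-zero integer polynomial in these coordinates that vanishes on $V$.

Let $\kappa$ be as in Lemma \ref{lemma::dichotomy}. Call a set $I$ of at least two indices \emph{small} if $[\IQ(x_I):\IQ]\leq N(x_I)^\kappa$. Applying Lemma \ref{lemma::degree} to the closures of the projections of $V$, we see that any $k+2$ indices contain a small set. The union of all small sets thus omits at most $k+1$ indices. The corresponding coordinates of $x$ form a set $A$ that satisfies the hypotheses of Lemma \ref{lemma::dichotomy}. Denote the resulting elements by $x_0,\dots,x_k$ after renumbering. They are a zero of one of our finitely many polynomials $f$.

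If the second alternative of Lemma \ref{lemma::dichotomy} holds, then $N_k^2\geq N(x_0,x_k)>B$. Theorem \ref{theorem::height} gives $h(z)\ll N_k\leq h(z)^{1-\gamma}$. This bounds $h(z)$, hence $N_k$, and hence $B$.

Suppose that the first alternative holds, and put $M_i=N(x_0,x_i)$ and $M=\max_iM_i$. Let $\mathcal{C}$ be a $\IQ$-irreducible component through $(x_0,\dots,x_k)$ of the curve
\begin{equation*}
\Phi_{M_1}(X_0,X_1)=\dots=\Phi_{M_k}(X_0,X_k)=0 .
\end{equation*}
Its geometric components are special curves without constant coordinates. If $f$ vanished on $\mathcal{C}$, the component through our point would lie in one of the finitely many maximal special subvarieties of $\{f=0\}$. For large $B$, this would be a fiber without constant coordinates, which is absurd.

The norm $G$ of $f$ from $\IQ(\mathcal{C})$ to $\IQ(X_0)$ is therefore non-zero. Since the $X_i$ are integral over $\IZ[X_0]$, we have $G\in\IZ[X_0]$ and $G(x_0)=0$. For almost all $t$ on the unit circle, $G(t)$ is a product of at most $M^{2k}$ values $f(t,t_1,\dots,t_k)$ with $\Phi_{M_i}(t,t_i)=0$. An isogeny of degree $M_i$ multiplies the imaginary part of a point of $\mathcal{F}$ by at most $M_i$, so $\log\max\{1,|t_i|\}\ll M$. Bounding $h(x_0)$ by the logarithmic Mahler measure of $G$, we obtain
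\begin{equation*}
h(x_0)\ll M^{2k+1}\leq h(x_0)^{1/2}.
\end{equation*}
This bounds $h(x_0)$, hence $M$, and hence $B$. The theorem is proved. \qed

\begin{proof}[Proof of Corollary \ref{corollary::pink}]
Let $x\in V$ lie on a special subvariety of dimension at most $l$, and let $I_0$ index its CM coordinates. By the Andr\'e--Oort theorem for the closure of the projection of $V$, the point $x_{I_0}$ lies on one of finitely many special subvarieties of dimension at most $k$. The other coordinates fall into at most $l$ isogeny classes. In each class, choose a maximal $B(V)$-separated set of coordinates. It has at most $m(k)$ elements by Theorem \ref{theorem::zilberpink}, and every other coordinate in the class is linked to one of them by an isogeny of degree at most $B(V)$. These conditions place $x$ on one of finitely many special subvarieties of dimension at most $k+m(k)l$.
\end{proof}

\section{Proof of Theorem \ref{theorem::independence}}\label{section::independence}

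Let $K_0$ be a number field over which $X$, $E$, $\varphi$, $\pi$ and the poles of $\varphi$ are defined. Let $X^\circ$ be the complement of these poles, and let $W\subset Y(1)\times E$ be its image under $(\varphi,\pi)$. Both projections of the curve $W$ have finite fibers. We call $P=(P_1,\dots,P_n)\in X^\circ(\IC)^n$ \emph{$B$-admissible} if the numbers $x_i=\varphi(P_i)$ are mutually isogenous and non-CM, and $x=(x_1,\dots,x_n)$ is $B$-separated.

We record a consequence of \eqref{equation::axschanuel} for $V=W^n$. Let $\beta=(\tau,\zeta)$ be a non-constant real analytic path in $u^{-1}(W^n)\subset\mathcal{H}^n\times\IC^n$. Note that $\tau_i$ is constant if and only if $\zeta_i$ is. Assume that the Zariski closure of $u\circ\beta$ contains a point whose projection to $Y(1)^n$ is $B$-separated, with $B$ large. Then $S$ is a fiber, and $\dim U\leq\dim T$ because $W^n\rightarrow E^n$ has finite fibers. Hence
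\begin{equation}\label{equation::graph}
w>\#\{i\mid\tau_i\text{ is non-constant}\}.
\end{equation}

\begin{lemma}\label{lemma::crude}
Let $n\geq 2$ and let $B$ be large in terms of $n$. If $P\in X^\circ(\IC)^n$ is $B$-admissible and the points $\pi(P_i)$ are linearly dependent, then $P$ is algebraic and $h(x_i)\ll N(x)^{5n^2}$ for all $i$.
\end{lemma}

\begin{proof}
Write $N=N(x)$. The modular equations linking $x_1$ to $x_2,\dots,x_n$ define a curve in $(X^\circ)^n$ over $\IQbar$. Take an irreducible component through $P$, and let $\mathcal{C}\subset E^n$ be the closure of its image. On this component, each coordinate is non-constant of degree $\ll N^{2n}$. Thus $\deg\mathcal{C}\ll N^{2n}$.

If $\mathcal{C}$ lay in a translate of a proper algebraic subgroup, an arc on the component would lift to a path with $w\leq 1+(n-1)$, contrary to \eqref{equation::graph}. Hence $\mathcal{C}$ meets each proper algebraic subgroup in finitely many points, and $P$ is algebraic.

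By \eqref{equation::pazuki}, the points of the component whose first $\varphi$-value is a root of unity have height $\ll\log N$. Zhang's inequality gives $h(\mathcal{C})\ll N^{2n}\log N$. Since $h(x_i)\ll 1+\hat h(\pi(P_i))$, the assertion follows from \eqref{equation::viada}.
\end{proof}

\begin{lemma}\label{lemma::degree2}
Let $n\geq 2$ and $\kappa>0$, and let $B$ be large in terms of $n$ and $\kappa$. If $P\in X^\circ(\IC)^n$ is $B$-admissible and the points $\pi(P_i)$ satisfy two independent $\IZ$-linear relations, then there is a set $I$ of at least two indices with $[\IQ(x_I):\IQ]\leq N(x_I)^\kappa$.
\end{lemma}

\begin{proof}
Passing to a subtuple, we may assume that no proper subtuple satisfies two independent relations. By Lemma \ref{lemma::crude}, the degree $d=[K_0(P):K_0]$ is finite. By the same lemma and \eqref{equation::masser}, there is a $2\times n$ integer matrix $a$ of rank $2$ whose rows are relations and whose entries are at most $H=(dN(x))^{O(1)}$ in absolute value. We may assume $H\geq N(x)^{10}$. By minimality, no column of $a$ vanishes.

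Write $E(\IC)=\IC/(\IZ\omega_1+\IZ\omega_2)$ and let $\Pi$ be a closed fundamental parallelogram. Consider the definable set of all tuples $(g,a,b_1,b_2;\tau,\zeta)$, where $g\in\GL_2^+(\IR)^n$, $a$ is a real $2\times n$ matrix of rank $2$ without zero columns, $b_1,b_2\in\IR^2$, and $(\tau,\zeta)\in\mathcal{F}^n\times\Pi^n$, subject to
\begin{equation*}
u(\tau,\zeta)\in W^n,\qquad\tau_i=g_i\tau_1\ \ (1\leq i\leq n),\qquad a\zeta=\omega_1b_1+\omega_2b_2 .
\end{equation*}
The conjugates of $P$ over $K_0$ give $\gg d$ distinct points $(\tau,\zeta)$. Each lifts to this set with $g,a,b_1,b_2$ integral of height $\ll H$.

Suppose that the counting theorem produces a path starting at one of these points. The field $\mathbb{F}=\IC(g,a,b_1,b_2)$ of functions on the path has transcendence degree at most $1$. Let $s\geq 1$ be the number of non-constant $\tau_i$. If $s=n$, then adjoining $\tau$ to $\mathbb{F}$ raises the transcendence degree by at most $1$, and adjoining $\zeta$ raises it by at most $n-2$. If $s<n$, then all $\tau_i$ lie in $\mathbb{F}$, and the $s$ non-constant $\zeta_i$ satisfy a non-trivial affine linear equation over $\mathbb{F}$. In both cases $w\leq s$, contrary to \eqref{equation::graph}.

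It follows that $d\ll H^{\kappa'}$ for every fixed $\kappa'>0$. Choosing $\kappa'$ small gives $d\ll N(x)^{\kappa/2}$, which suffices because $N(x)>B$.
\end{proof}

We can now prove the theorem. For CM classes, it follows from \cite[Corollary 1.3]{PT2022}, which states that any sufficiently large set of images of CM-points under $W$ contains $r+1$ independent points. We may therefore assume that $\Sigma$ is non-CM.

Let $b\geq 1$ be the number of poles of $\varphi$. Apply Lemma \ref{lemma::dichotomy} with
\begin{equation*}
k=r+b,\qquad\varepsilon=\frac{1}{20(k+1)^2},\qquad n=m_0+r+1 .
\end{equation*}
For fixed $B$, each number is linked to only boundedly many others by isogenies of degree at most $B$. It thus suffices to show that, for large $B$, there is no $B$-admissible $P\in X^\circ(\IC)^n$ such that the $\pi(P_i)$ generate a group of rank at most $r$.

Suppose that there is one. It is algebraic by Lemma \ref{lemma::crude}. Define small sets of indices as in Section \ref{section::zilberpink}. By Lemma \ref{lemma::degree2}, any $r+2$ indices contain a small set. The union of the small sets hence gives a set $A$ to which Lemma \ref{lemma::dichotomy} applies. After renumbering, we denote the resulting elements by $x_i=\varphi(P_i)$, $0\leq i\leq k$.

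If the first alternative holds, then $N(x_i,x_j)\leq h(x_0)^{2\varepsilon}$ for $0\leq i,j\leq k$. The points $\pi(P_0),\dots,\pi(P_k)$ are dependent, so Lemma \ref{lemma::crude} gives $h(x_0)\ll h(x_0)^{1/2}$. This bounds $B$.

Assume that the second alternative holds. Then $h(z)\geq N_k>B^{1/2}$ is large, and $h(x_i)\ll h(z)$ by \eqref{equation::pazuki}. Fix an integral Weierstrass equation for $E$, and let $t$ be the usual parameter of its formal group. For a pole $C$ of $\varphi$, let $e_C>0$ be the ramification index of $\pi$ at $C$ divided by that of $\varphi$. There is a finite set $\Omega_0\ni\infty$ of places of $\IQ$ with the following property. Let $P'\in X^\circ(\IQbar)$, and let $v$ be a place at which $\lambda_v(\varphi(P'))$ is positive, and sufficiently large if $v$ lies over $\Omega_0$. Then, for some pole $C$, the point $Q=\pi(P')-\pi(C)$ lies in the formal group (in a fixed small neighborhood of the origin if $v$ is archimedean), and
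\begin{equation}\label{equation::cusp}
-\log|t(Q)|_v=e_C\lambda_v(\varphi(P'))+O(1),
\end{equation}
with no error term unless $v$ lies over $\Omega_0$. Indeed, both $1/\varphi$ and $t(\pi(\cdot)-\pi(C))$ are powers of a local parameter at $C$ times units, and this remains true on a smooth model of $X$ outside finitely many primes.

For each choice of poles $C_0,\dots,C_k$, the $k+1$ points $Q_i=\pi(P_i)-\pi(C_i)$ lie in a group of rank at most $r+b=k$. Their heights and the degree of their field of definition are $\ll h(z)$. By \eqref{equation::masser}, we can fix for each choice a non-trivial relation
\begin{equation}\label{equation::relation}
a_0Q_0+\dots+a_kQ_k=0,\qquad|a_i|\leq H:=h(z)^{c_5},
\end{equation}
where $c_5\geq 1$ is a constant. Let $\Omega$ consist of $\Omega_0$ and the primes dividing a non-zero coefficient of one of these $b^{k+1}$ relations. Put $\Theta=c_6\log H$ with a large constant $c_6$. Then
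\begin{equation*}
\#\Omega\cdot\Theta N_k\ll h(z)^{1-\gamma}(\log h(z))^2 .
\end{equation*}
For large $B$, Lemma \ref{lemma::place} therefore provides a place $v$. Choose the poles $C_i$ such that \eqref{equation::cusp} holds for $P_i$ at $v$. From \eqref{equation::hierarchy}, we obtain
\begin{equation}\label{equation::dominant}
0<|t(Q_s)|_v\leq|t(Q_i)|_v^2<1\qquad(0\leq s<i\leq k).
\end{equation}
Let $i$ be the largest index with $a_i\neq 0$ in the corresponding relation \eqref{equation::relation}.

If $v$ does not lie over $\Omega$, then $a_i$ is a $v$-adic unit, so $|t(a_iQ_i)|_v=|t(Q_i)|_v\neq 0$. By \eqref{equation::dominant}, the parameter of $\sum_{s<i}a_sQ_s$ is strictly smaller. This contradicts \eqref{equation::relation}.

If $v$ lies over $\Omega$, then $|t(Q_s)|_v\leq H^{-3}$ for all $s$ by the choice of $\Theta$. If $v$ is finite, its residue characteristic is at most $H$. In either case, the formal logarithms $\ell_s$ of the $Q_s$ are defined, and $|\ell_s|_v$ lies between $|t(Q_s)|_v/2$ and $2|t(Q_s)|_v$. We have $\sum_sa_s\ell_s=0$; for archimedean $v$, this holds because the sum is a period of absolute value $\ll H^{-2}$. As $|a_i|_v\geq H^{-1}$ and $|a_s|_v\leq H$, we deduce from \eqref{equation::dominant} that
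\begin{equation*}
H^{-1}|t(Q_i)|_v\ll H|t(Q_i)|_v^2\leq H^{-2}|t(Q_i)|_v .
\end{equation*}
This bounds $H$, and hence $B$. The proof is complete. \qed

\end{document}
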